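\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,booktabs,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\hh}{\mathfrak{h}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\CH}{\mathcal{H}}
\newcommand{\CS}{\mathcal{S}}
\newcommand{\CT}{\mathcal{T}}
\newcommand{\CU}{\mathcal{U}}
\newcommand{\CV}{\mathcal{V}}
\newcommand{\GG}{\mathscr{G}}
\newcommand{\PP}{\mathscr{P}}
\newcommand{\pp}{\mathsf{p}}
\newcommand{\qq}{\mathsf{q}}
\newcommand{\lin}{\mathrm{lin}}
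\newcommand{\dk}{\bar d k}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Lim}{Lim}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\Av}{Av}

\title{Subcriticality is necessary for reversible SPDEs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The results of \cite{BHZ,CH,BCCH} renormalise essentially every subcritical semilinear SPDE. We prove a converse for reversible equations driven by additive space-time white noise. It holds in every dimension, for any number of components, and for arbitrary counterterms in the potential. The time increments of every limit of stationary lattice approximations are asymptotically Gaussian, with possibly random coefficients, at small and at large scales. A limit that scales like a critical equation is itself of this form. A limit of reaction-diffusion systems that scales like a supercritical equation has the law of the linear equation.

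Behind these statements is a bound, uniform over all potentials, on the number of scales at which a Langevin dynamics can fail to be Gaussian. The proof uses neither convexity, nor correlation inequalities, nor smallness of a coupling constant.
\end{abstract}

\tableofcontents

\section{Introduction}

This article is concerned with the boundary of the programme that was started in \cite{Hai} and completed, for local solutions, in \cite{BHZ,CH,BCCH}. Its outcome is a black box. Given a subcritical system of stochastic PDEs satisfying a few mild assumptions, one can add counterterms to its regularisations so that their solutions converge. It is generally believed that subcriticality is a requirement of the equations and not merely of the method. Our aim is to prove a theorem to this effect. The difficulty lies in the quantifier: such a theorem has to cover \emph{every} choice of counterterms, including those that perturbation theory would never suggest.

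To be concrete, consider the system
\begin{equation}\label{e:SPDE}
\partial_t\Phi=\Delta\Phi-\lambda\, DV(\Phi)+\sqrt2\,\xi\;,\qquad \Phi\colon\R\times\R^d\to\R^n\;,
\end{equation}
where $\xi$ is space-time white noise and $V$ is homogeneous of degree $p$. The rescaling $\Phi\mapsto\delta^{(d-2)/2}\Phi(\delta^2\cdot,\delta\,\cdot)$ preserves the linear equation and formally turns $\lambda$ into $\delta^a\lambda$, where
\begin{equation}\label{e:a}
a=d-p(d-2)/2\;.
\end{equation}
If $a>0$, the nonlinearity disappears at small scales and the equation is subcritical. If $a=0$, the equation is critical and looks the same at all scales. If $a<0$, it is supercritical and the nonlinearity disappears at large scales.

To renormalise \eqref{e:SPDE}, one places it on a lattice of mesh $\eps$ and considers
\begin{equation}\label{e:reg}
\partial_t\Phi_\eps=\Delta_\eps\Phi_\eps-DV_\eps(\Phi_\eps)+\sqrt2\,\xi_\eps\;,
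\end{equation}
where $V_\eps$ differs from $\lambda V$ by counterterms. We assume nothing about the way in which $V_\eps$ depends on $\eps$. It need not be polynomial or symmetric, and it may be arbitrarily far from convex. The following is an informal version of Theorem~\ref{t:converse}.

\begin{theorem}[Metatheorem]
Let $\Phi$ be any limit in law of stationary solutions to \eqref{e:reg}, observed through its time increments.
\begin{enumerate}
\item Under the above rescaling, $\Phi$ converges to a mixture of Gaussian fields as $\delta\to0$, and also as $\delta\to\infty$.
\item If $\Phi$ is scale invariant and ergodic, then it is Gaussian.
\item If $\Phi$ converges as $\delta\to\infty$ to the solution of \eqref{e:SPDE} with $\lambda=0$, then it has the law of that solution.
\end{enumerate}
\end{theorem}

The first item says that whatever one obtains by renormalisation has the defining property of a subcritical equation: nonlinear effects vanish on small scales. The other two exclude nonlinear limits with critical and with supercritical scaling.

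\begin{remark}\label{r:scope}
We do not prove that all limits are linear once $d$ is large. The theorem leaves room for a non-Gaussian limit that interpolates between two different Gaussian laws, as $\Phi^4_3$ does and as an asymptotically free critical equation would. Excluding such interpolations in high dimensions, for arbitrary potentials, remains open.
\end{remark}

\subsection{A review of earlier work}

The strongest known evidence for the necessity of subcriticality concerns invariant measures. Aizenman \cite{Aiz} and Fr\"ohlich \cite{Fro} for $d>4$, and Aizenman and Duminil-Copin \cite{ADC} for $d=4$, showed that the continuum limits of the ferromagnetic scalar $\phi^4$ measure with decaying correlations are Gaussian, whatever the coupling and the mass. These proofs depend on geometric representations and correlation inequalities that are specific to this class of potentials, and they do not address the dynamics.

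For the equations themselves, the results we know of fix both the nonlinearity and the renormalisation. The unrenormalised Allen--Cahn equation in $d=2$ has a trivial limit \cite{HRW}. Several critical and supercritical equations have Gaussian limits when the coupling is sent to zero at a prescribed rate; see for example \cite{CET,CGT} and, for the four-dimensional Anderson model, \cite{GR,DS}. The non-Gaussian objects constructed in \cite{CSZ} (multiplicative noise) and in \cite{OTTW} (radial fields) lie outside the class considered here.

Our starting point is the Witten Laplacian on one-forms, which was brought into statistical mechanics by Helffer and Sj\"ostrand \cite{HS}. Naddaf and Spencer \cite{NS} and Giacomin, Olla and Spohn \cite{GOS} homogenised it for a fixed uniformly convex potential, using ellipticity. We use only that it is nonnegative, which is true for every potential.

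After a Bloch decomposition, it becomes a nonnegative family of operators in which $V$ enters only through the value at zero momentum. We factorise this family using Rosenblum's operator version of the Fej\'er--Riesz theorem \cite{Ros}. The scale of observation then appears essentially only through two monotone functions of a single self-adjoint operator. A bounded monotone function changes appreciably only boundedly many times, and this is the source of all our results.

The effective operator that appears in the limit is of Kipnis--Varadhan type \cite{KV}, and factorised Bloch families are the basis of the homogenisation theory of Birman and Suslina \cite{BS}. Counting exceptional scales with a monotone quantity is the idea of quantitative differentiation \cite{Che}. We derive uniform bounds from convergence in an ultraproduct in the manner of \cite{AI}. Theorem~\ref{t:rigid} can be viewed as a dynamical relative of the Jost--Schroer theorem, see \cite{Poh}.

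\subsection{Outline of the paper}

Section~\ref{s:main} introduces the class of equations, states the three main theorems and gives applications. It requires no knowledge of regularity structures. Section~\ref{s:op} contains the operator theory and ends with Proposition~\ref{p:ladder}, a convergence statement along sequences of separated scales, which is proved in Section~\ref{s:ladder}. The main theorems are deduced in Section~\ref{s:proofs}. Appendix~\ref{s:app} constructs the dynamics and its linearisation in infinite volume.

\section{A converse to the black box theorem}\label{s:main}

\subsection{Preliminary notation}

We fix integers $d,n\ge1$ and a number $M\ge1$. The letter $K$ denotes constants that depend only on $d$, $n$, $M$ and on the parameters indicated. For $\phi\colon\Z^d\to\R^n$, we set $\tau_x\phi=\phi_{x+\cdot}$ and we write $\nabla\phi_x\in\R^{nd}$ for the forward differences at $x$. We set $\hat f(k)=\int e^{-ik\cdot z}f(z)\,dz$ and $\dk=(2\pi)^{-d}dk$. Inner products are antilinear in the first argument.

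\subsection{Regularised equations}

We work in lattice units, with formal Hamiltonians
\[
H(\phi)=\sum_{x\in\Z^d}\big(V(\phi_x)+U(\phi_x,\nabla\phi_x)\big)\;.
\]

\begin{definition}\label{d:system}
A \emph{system} is a triple $(U,V,\mu)$ with the following properties.
\begin{enumerate}
\item $U$ is smooth and $\|D^2U\|_\infty\le M$.
\item $V$ is smooth, $DV$ grows at most polynomially, and $D^2V$ is bounded from below.
\item $\mu$ is a translation invariant Gibbs measure for $H$ under which $\phi_0$ has moments of all orders.
\end{enumerate}
We call it a \emph{reaction-diffusion system} if $U=\frac12|\nabla\phi|^2$.
\end{definition}

None of our constants depends on $V$ or $\mu$. In particular, the bounds in the last two items are purely qualitative. To each system we associate the solution $(\phi(t))_{t\in\R}$ of
\begin{equation}\label{e:SDE}
d\phi_x=-\partial_xH(\phi)\,dt+\sqrt2\,dW_x\;,\qquad x\in\Z^d\;,
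\end{equation}
which is stationary and reversible with marginal $\mu$; see Appendix~\ref{s:app}. Here the $W_x$ are independent $\R^n$-valued Brownian motions.

For a reaction-diffusion system with $V(u)=\eps^dV_\eps(\eps^{-(d-2)/2}u)$, the field $\Phi_\eps(t,\eps x)=\eps^{-(d-2)/2}\phi_x(t/\eps^2)$ solves \eqref{e:reg}. Thus arbitrary counterterms amount to an arbitrary sequence of potentials $V$. The freedom in $U$ allows in addition for nonlinearities and counterterms involving gradients.

\subsection{Increments and Gaussian laws}

Let $\CT$ be the space of finitely supported maps $t\mapsto\alpha_t$ from $\R$ to $C_c^\infty(\R^d;\R^n)$ such that $\sum_t\alpha_t=0$. The increments of a system at scale $L\ge1$ are the random variables
\begin{equation}\label{e:Psi}
\Psi^L(\alpha)=L^{-(d+2)/2}\sum_t\sum_{x\in\Z^d}\alpha_t(x/L)\cdot\phi_x(L^2t)\;,\qquad\alpha\in\CT\;.
\end{equation}
We write $\Psi_t(f)$ for $\Psi(\alpha)$ when $\alpha_t=f$, $\alpha_0=-f$ and $\alpha$ vanishes elsewhere. With $\eps=1/L$, $\Psi^L_t(f)$ is $\Phi_\eps(t)-\Phi_\eps(0)$ tested against $f$.

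Space-time translations act on $\CT$, and so do the dilations $\alpha\mapsto\alpha^\delta$ given by $\alpha^\delta_{\delta^2t}=\delta^{-(d+2)/2}\alpha_t(\cdot/\delta)$. Setting $(\CS_\delta\Psi)(\alpha)=\Psi(\alpha^\delta)$, one has $\CS_\delta\Psi^L=\Psi^{\delta L}$.

Let $\PP$ be the set of laws of random linear functionals on $\CT$ such that
\[
\E|\Psi_t(f)-\Psi_s(f)|^2\le2|t-s|\,\sup_{L\ge1}L^{-d}\sum_x|f(x/L)|^2\;,
\]
equipped with convergence of finite-dimensional distributions. By this bound, such a law is determined by countably many $\alpha$, so that $\PP$ is compact and metrisable. We fix a metric $\dist$ on it, and we do not distinguish between a functional and its law. By Proposition~\ref{p:witten}(a) below, $\Psi^L\in\PP$ for every system and every $L\ge1$.

\begin{definition}
A \emph{renormalised limit} is a limit in $\PP$ of $\Psi^{L_N}_N$, for some sequence of systems indexed by $N$ and some $L_N\to\infty$.
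\end{definition}

Any choice of counterterms therefore has renormalised limits along subsequences. The simplest one is the law $\Psi^\lin$ of the increments of the linear equation $\partial_t\Phi=\Delta\Phi+\sqrt2\,\xi$. It is centred Gaussian with
\[
\E\,\Psi^\lin(\alpha)^2=2\iint\Big|\sum_{t>r}e^{-(t-r)|k|^2}\hat\alpha_t(k)\Big|^2\dk\,dr\;.
\]

\begin{definition}\label{d:G}
We write $\Psi\in\GG$ if there is a random nonnegative quadratic form $\Theta$ on $\CT$ such that
\[
\E\,e^{i\Psi(\alpha)}=\E\,e^{-\Theta(\alpha)/2}\qquad\text{for all }\alpha\in\CT\;,
\]
and such that, for each $\alpha$, the value $\Theta(\alpha)$ is almost surely unchanged by any given space-time translation or dilation of $\alpha$.
\end{definition}

As usual, linear and quadratic identities are required to hold almost surely on each finite-dimensional subspace. In words, $\GG$ consists of the mixtures of stationary, scale invariant, centred Gaussian laws. It contains $\Psi=0$, which describes a dynamics that is frozen, or whose fluctuations are negligible, at the given scale.

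\subsection{The main theorems}

Our first result describes how an arbitrary system depends on the scale of observation. A \emph{dyadic interval} is an interval $[2^i,2^{i+1})$ with $i\ge0$.

\begin{theorem}\label{t:count}
For every $\eta>0$ there exists $K=K(\eta,d,n,M)$ with the following property. For every system, one can remove at most $K$ dyadic intervals from $[1,\infty)$ so that, for each connected component $J$ of the remaining set, there exists $\Psi_J\in\GG$ with
\[
\sup_{L\in J}\dist(\Psi^L,\Psi_J)\le\eta\;.
\]
\end{theorem}

The location of the exceptional intervals depends on the potential. From this point of view, renormalising a subcritical equation consists in choosing $V_\eps$ so that some of them sit at the scale $1/\eps$. The second result states that closeness to the linear equation propagates from large scales to small ones.

\begin{theorem}\label{t:rigid}
For every $\eta>0$ there exists $\eta'>0$ such that, for every reaction-diffusion system and all $1/\eta'\le\ell\le L$,
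\[
\dist(\Psi^L,\Psi^\lin)\le\eta'\quad\Longrightarrow\quad\dist(\Psi^\ell,\Psi^\lin)\le\eta\;.
\]
\end{theorem}

We can now state the converse to the black box theorem. We call $\Psi$ \emph{ergodic} if it is ergodic under spatial translations. This is the case, for instance, if it is a translation equivariant functional of a white noise.

\begin{theorem}\label{t:converse}
Let $\Psi$ be a renormalised limit.
\begin{enumerate}
\item $\CS_\delta\Psi$ converges as $\delta\to0$ and as $\delta\to\infty$. Both limits belong to $\GG$.
\item If $\CS_\delta\Psi=\Psi$ in law for some $\delta\ne1$, then $\Psi\in\GG$. If $\Psi$ is also ergodic, then it is Gaussian.
\item If $\Psi$ is a limit of reaction-diffusion systems and $\CS_\delta\Psi\to\Psi^\lin$ as $\delta\to\infty$, then $\Psi=\Psi^\lin$.
\end{enumerate}
\end{theorem}

\begin{remark}
The theorems concern increments, and they say nothing about a time-independent component of the field. The constants in Theorems~\ref{t:count} and~\ref{t:rigid} are obtained by compactness and are not explicit.
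\end{remark}

\subsection{Applications}

Following \cite[Sec.~1]{BCCH}, one should think of a solution theory as a family of solutions indexed by coupling constants. We ask only that this family has the scaling of the formal equation and that it reduces to the linear equation at zero coupling.

\begin{corollary}\label{c:family}
Let $a\le0$ and let $(\Psi_\lambda)_{\lambda>0}$ be renormalised limits of reaction-diffusion systems. Assume that $\CS_\delta\Psi_\lambda=\Psi_{\delta^a\lambda}$ in law for all $\delta,\lambda>0$.
\begin{enumerate}
\item If $a=0$, then every $\Psi_\lambda$ belongs to $\GG$.
\item If $a<0$ and $\Psi_\lambda\to\Psi^\lin$ as $\lambda\to0$, then $\Psi_\lambda=\Psi^\lin$ for every $\lambda$.
\end{enumerate}
\end{corollary}

\begin{proof}
The first claim is Theorem~\ref{t:converse}(2). For the second, $\CS_\delta\Psi_\lambda=\Psi_{\delta^a\lambda}\to\Psi^\lin$ as $\delta\to\infty$, so that Theorem~\ref{t:converse}(3) applies.
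\end{proof}

\subsubsection{The dynamical $\Phi^4_d$ model}

Here $a=4-d$. In \cite[Sec.~2]{BCCH}, this equation is solved in every effective dimension $d<4$. For $d=4$, no choice of counterterms yields a scale invariant solution other than a Gaussian mixture. For $d>4$, none yields a nonlinear family of massless solutions with the scaling of the equation that is continuous at $\lambda=0$.

This holds for any number of components and any quartic form. It remains true if one adds counterterms of arbitrarily high degree, as the perturbative non-renormalisability for $d>4$ would suggest.

\subsubsection{Other equations}

Nothing in the argument refers to the degree four. By \eqref{e:a}, the first part of Corollary~\ref{c:family} applies to $\Phi^6_3$, and the second to $\Phi^p_3$ for all $p>6$.

The potential may also be trigonometric or exponential. For example, one may take the two-dimensional sine-Gordon model with a mass term, with arbitrary $\eps$-dependent amplitude and frequency. Theorem~\ref{t:converse}(1) shows that all of its limits are Gaussian mixtures at small scales, including those taken at or beyond $\beta^2=8\pi$.

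\section{Operator theory and main proposition}\label{s:op}

\subsection{The Witten Laplacian}

Fix a system. Let $P_t$ be the transition semigroup of \eqref{e:SDE}, which is self-adjoint on $L^2(\mu)$. Set $\hh=L^2(\mu;\C^n)$ and $T_xu=u\circ\tau_x$. We identify $\C^n$ with the constant functions in $\hh$. The Hessian of $H$ is of the form
\begin{equation}\label{e:hess}
\partial_x\partial_yH(\phi)=\mathbf 1_{x=y}D^2V(\phi_x)+\kappa_{y-x}(\tau_x\phi)\;,
\end{equation}
where $|\kappa_z|\le K$ and $\kappa_z=0$ for $|z|>2$. We view $\kappa_z$ as a multiplication operator on $\hh$. All the information about the dynamics that we need is collected in the following statement, which is proved in Appendix~\ref{s:app}.

\begin{proposition}\label{p:witten}
Let $f\colon\Z^d\to\R^n$ be finitely supported and set $X(\phi)=\sum_xf_x\cdot\phi_x$.
\begin{enumerate}
\item[(a)] For every $q\ge1$, the $L^q$ norm of $X(\phi(t))-X(\phi(s))$ is at most that of a centred Gaussian variable of variance $2|t-s|\,\|f\|_{\ell^2}^2$.
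\item[(b)] There is a strongly continuous semigroup $S_t$ of self-adjoint contractions on $\ell^2(\Z^d;\hh)$, independent of $f$, such that for $s\le t$
\[
X(\phi(t))=P_{t-s}X(\phi(s))+\sqrt2\int_s^t\sum_x(S_{t-r}f)_x(\phi(r))\cdot dW_x(r)\;.
\]
\item[(c)] There is a self-adjoint operator $A$ on $\hh$ such that, for every $p\in\R^d$,
\begin{equation}\label{e:fibre}
\CH(p)=A+\sum_z(e^{ip\cdot z}-1)\,\kappa_zT_z
\end{equation}
is self-adjoint and nonnegative. The unitary map
\[
u\mapsto\Big(\int_{[-\pi,\pi]^d}e^{ip\cdot x}\,T_xu(p)\,\bar dp\Big)_{x\in\Z^d}
\]
from $L^2([-\pi,\pi]^d,\bar dp;\hh)$ to $\ell^2(\Z^d;\hh)$ conjugates multiplication by $e^{-t\CH(p)}$ to $S_t$.
\end{enumerate}
\end{proposition}

We have no information about $A$ other than the positivity of \eqref{e:fibre}. On the other hand, $\CH(p)-A$ is bounded by a constant that does not depend on $V$.

\subsection{Factorisation}

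We use the following case of Rosenblum's theorem \cite{Ros}. Suppose that $Z(t)=Z_{-1}e^{-it}+Z_0+Z_1e^{it}$ is nonnegative for all real $t$, where the $Z_i$ are bounded operators on a separable Hilbert space. Then there are bounded operators $X_0,X_1$ such that $Z(t)=(X_0+e^{it}X_1)^*(X_0+e^{it}X_1)$.

\begin{lemma}\label{l:factor}
Let $A$ and $B$ be self-adjoint, with $B$ bounded, and let $c>0$. Assume that $A+\theta B+c\theta^2\ge0$ for all $\theta\in\R$. Then there is an operator $Y$ with $\|Y\|\le\sqrt c+\|B\|$ such that
\begin{equation}\label{e:factor}
\langle u,Bv\rangle=\langle A^{1/2}u,Yv\rangle+\langle Yu,A^{1/2}v\rangle\qquad\text{for }u,v\in\mathrm{Dom}(A^{1/2})\;.
\end{equation}
\end{lemma}

\begin{proof}
Let $P$ be the spectral projection of $A$ on $[0,1]$. On the range of $P$, the expression
\[
\cos^2(t/2)\,A+\cos(t/2)\sin(t/2)\,PBP+c\sin^2(t/2)
\]
is a nonnegative trigonometric polynomial of degree one with bounded coefficients. Multiplying its factor by $e^{-it/2}$, we can write it as $G(t)^*G(t)$ with $G(t)=\cos(t/2)X+\sin(t/2)X'$. On the range of $P$ we therefore have
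\[
X^*X=A\;,\qquad X'^*X'=c\;,\qquad PBP=X^*X'+X'^*X\;.
\]
By polar decomposition, $X=OA^{1/2}$ for a partial isometry $O$. Hence \eqref{e:factor} holds for $PBP$, with $Y=O^*X'P$.

For the remainder, write $B-PBP=E+E^*$ with $E=P^\perp B(P+\frac12P^\perp)$. Then \eqref{e:factor} holds for $B-PBP$, with $Y=A^{-1/2}E$, whose norm is at most $\|B\|$. The sum of these two operators has the required properties.
\end{proof}

Define the bounded self-adjoint operators
\[
B(k)=i\sum_z(k\cdot z)\,\kappa_zT_z\;,\qquad C(k)=-\frac12\sum_z(k\cdot z)^2\,\kappa_zT_z\;.
\]
The generator at scale $L$ is
\[
\CH_L(k):=L^2\CH(k/L)=L^2A+LB(k)+C_L(k)\;,
\]
where the last equality defines $C_L$. By Taylor's formula, $\|C_L(k)\|\le K_0|k|^2$ for a constant $K_0=K_0(d,n,M)$, and $\|C_L(k)-C(k)\|\le K|k|^3/L$. Moreover, $C_L$ is locally Lipschitz in $k$, uniformly in $L$. The positivity of $\CH(p)$ gives
\begin{equation}\label{e:pencil}
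A+B(p)+K_0|p|^2\ge0\qquad\text{for all }p\in\R^d\;.
\end{equation}
We apply Lemma~\ref{l:factor} in each coordinate direction and take linear combinations. This yields operators $Y(k)$, linear in $k$ and with $\|Y(k)\|\le K|k|$, such that \eqref{e:factor} holds for the pair $B(k)$, $Y(k)$. Finally, we set
\[
\pp_L=(1+L^2A)^{-1/2}\;,\qquad\qq_L=LA^{1/2}\pp_L\;.
\]
These are commuting nonnegative operators with $\pp_L^2+\qq_L^2=1$. The first is decreasing in $L$ and the second is increasing.

\begin{lemma}\label{l:res}
One has $R_L(k):=(1+\CH_L(k))^{-1}=\pp_L\,Q_L(k)^{-1}\,\pp_L$, where
\begin{equation}\label{e:Q}
Q_L(k)=1+\qq_LY(k)\pp_L+\pp_LY(k)^*\qq_L+\pp_LC_L(k)\pp_L\ \ge\ \frac1{2+12K_0|k|^2}\;.
\end{equation}
The maps $k\mapsto R_L(k)$ on $\R^d$ and $(s,k)\mapsto e^{-s\CH_L(k)}$ on $(0,\infty)\times\R^d$ are continuous in norm, uniformly over all systems and all $L\ge1$.
\end{lemma}

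\begin{proof}
By \eqref{e:factor}, $Q_L(k)=\pp_L(1+\CH_L(k))\pp_L$ in the sense of forms. Taking $p=2k/L$ in \eqref{e:pencil} gives
\[
\CH_L(k)\ge\tfrac12L^2A-3K_0|k|^2\;.
\]
Let $\theta=(1+6K_0|k|^2)^{-1}$. Since $\CH_L(k)\ge0$,
\[
1+\CH_L(k)\ge1+\theta\CH_L(k)\ge\tfrac\theta2(1+L^2A)\;.
\]
This proves the lower bound in \eqref{e:Q}, and with it the formula for $R_L$.

It follows that $R_L$ is locally Lipschitz in $k$, uniformly. Furthermore,
\begin{equation}\label{e:Fs}
e^{-s\CH_L(k)}=F_s(R_L(k))\;,\qquad F_s(r)=e^{-s(1/r-1)}\;,\quad F_s(0)=0\;.
\end{equation}
The function $F$ is jointly continuous on $(0,\infty)\times[0,1]$, so the last claim follows by polynomial approximation.
\end{proof}

\subsection{The effective operator}

\begin{definition}
A \emph{ladder} consists of a sequence of systems indexed by $N$ and of scales $L_{N,j}$, $j\ge1$, such that $L_{N,j}\to\infty$ as $N\to\infty$ for each $j$, and such that one of the following holds.
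\begin{itemize}
\item For each $j$, one has $L_{N,j+1}\ge2L_{N,j}$ for all large $N$.
\item For each $j$, one has $L_{N,j+1}\le L_{N,j}/2$ for all large $N$.
\end{itemize}
\end{definition}

We fix a non-principal ultrafilter $\CU$ on the integers and write
\[
\Lim=\lim_{j\to\infty}\lim_{N\to\CU}\;.
\]
Given a sequence of systems, let $\hh_\CU$ be the ultraproduct of the spaces $\hh_N$. This is the Hilbert space of bounded sequences $(u_N)$, with inner product $\lim_\CU\langle u_N,v_N\rangle$, modulo null sequences. A bounded sequence of operators defines an operator on $\hh_\CU$. This correspondence preserves sums, products, adjoints and order, and hence the continuous functional calculus.

Given a ladder, we write $\pp_j$, $\qq_j$, $Q_j(k)$, $R_j(k)$ and $\mathsf E_j(s,k)$ for the operators on $\hh_\CU$ obtained from $\pp_L$, $\qq_L$, $Q_L(k)$, $R_L(k)$ and $e^{-s\CH_L(k)}$ with $L=L_{N,j}$. The operators $Y(k)$ and $C(k)$ on $\hh_\CU$ do not depend on $j$.

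\begin{lemma}\label{l:eff}
For every ladder, there exist an orthogonal projection $\Pi$ on $\hh_\CU$ and bounded nonnegative operators $\Sigma(k)$ on its range, given by a homogeneous quadratic polynomial in $k$, such that
\[
\mathsf E_j(s,k)\to e^{-s\Sigma(k)}\Pi\qquad\text{strongly as }j\to\infty\;,
\]
for all $s>0$ and $k\in\R^d$.
\end{lemma}

\begin{proof}
The operators $\pp_j^2$ are bounded and monotone in $j$, so they converge strongly to some operator $\Pi$. One has $x(1+x)^{-2}\le\min(x,1/x)$, and consecutive values of $L_{N,j}^2$ differ by a factor of at least $4$. The spectral theorem thus gives
\[
\sum_j\pp_j^2(1-\pp_j^2)\le3\;.
\]
Hence $\Pi(1-\Pi)=0$, so that $\Pi$ is a projection. Taking square roots, $\pp_j\to\Pi$ and $\qq_j\to\Pi^\perp$ strongly.

Since $L_{N,j}\to\infty$, the operators $C_L(k)$ define $C(k)$ on $\hh_\CU$. By \eqref{e:Q}, $Q_j(k)$ converges strongly to
\[
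Q(k)=1+\Pi^\perp Y(k)\Pi+\Pi Y(k)^*\Pi^\perp+\Pi C(k)\Pi\;.
\]
The inverses converge strongly as well, because they are uniformly bounded. Therefore $R_j(k)\to\Pi Q(k)^{-1}\Pi$. By the Schur complement formula, this limit equals $(1+\Sigma(k))^{-1}\Pi$, where
\[
\Sigma(k)=\Pi\big(C(k)-Y(k)^*\Pi^\perp Y(k)\big)\Pi\;.
\]
Since $0\le R_j(k)\le1$, one has $\Sigma(k)\ge0$. We conclude by \eqref{e:Fs}.
\end{proof}

\subsection{The main proposition}

\begin{proposition}\label{p:ladder}
For every ladder, $\Lim\Psi_N^{L_{N,j}}$ exists in $\PP$ and belongs to $\GG$.
\end{proposition}

\section{Proof of Proposition~\ref{p:ladder}}\label{s:ladder}

We write $\Psi^L(\alpha)$ as a martingale up to a small error. By Lemma~\ref{l:eff}, its integrand is close to a finite combination of stationary fields that do not depend on $j$. A second monotone quantity shows that the space-time averages of such fields stabilise, and the martingale central limit theorem then concludes the proof.

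\subsection{A martingale representation}\label{s:mart}

Fix $\alpha\in\CT$, let $[t_-,t_+]$ contain its support, and let $S\ge1+2|t_-|$. Denote by $X_t$ the linear function of $\phi$ with coefficients $L^{-(d+2)/2}\alpha_t(\cdot/L)$, so that $\sum_tX_t=0$. Proposition~\ref{p:witten}(b) gives
\begin{equation}\label{e:split}
\Psi^L(\alpha)=\rho+\mathcal M\;,\qquad\rho=\sum_t\big(P_{L^2(t+S)}-P_{L^2(t_-+S)}\big)X_t\big(\phi(-L^2S)\big)\;,
\end{equation}
where $\mathcal M$ is the terminal value of a continuous martingale started from $0$ at time $-L^2S$.

Let $\nu_t$ be the spectral measure of $X_t$ for minus the generator of $P$. By Proposition~\ref{p:witten}(a), $\int\gamma\,\nu_t(d\gamma)\le K_\alpha L^{-2}$. For $a>0$ and $b,\gamma\ge0$, one has $e^{-2a\gamma}(1-e^{-b\gamma})^2\le b^2\gamma/a$. It follows that, uniformly over all systems and scales,
\begin{equation}\label{e:rho}
\E\rho^2\le K_\alpha/S\;.
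\end{equation}

To compute the bracket of $\mathcal M$, set $\hat f^L(k)=L^{-d}\sum_xf(x/L)e^{-ik\cdot x/L}$ for $k\in[-\pi L,\pi L]^d$, and $\hat f^L(k)=0$ otherwise. By Poisson summation, $\hat f^L\to\hat f$ in $L^2$ as $L\to\infty$. Define
\[
\beta^L_r(k)=\sum_{t>r}e^{-(t-r)\CH_L(k)}\hat\alpha^L_t(k)\in\hh\;.
\]
Write $\|\cdot\|_S$ for the norm of $L^2([-S,t_+]\times\R^d,dr\,\dk;\hh)$. For $\gamma$ in this space and supported in $k\in[-\pi L,\pi L]^d$, set
\[
\CV_L(\gamma)=2\int_{-S}^{t_+}L^{-d}\sum_x\Big|\int e^{ik\cdot x/L}\,\gamma_r(k)\big(\tau_x\phi(L^2r)\big)\,\dk\Big|^2dr\;.
\]
By Proposition~\ref{p:witten}(c), the bracket of $\mathcal M$ is $\CV_L(\beta^L)$. Stationarity, Parseval's identity and the Cauchy--Schwarz inequality give
\begin{equation}\label{e:V}
\E\,\CV_L(\gamma)=2\|\gamma\|_S^2\;,\qquad
\E|\CV_L(\gamma)-\CV_L(\gamma')|\le2\|\gamma-\gamma'\|_S\big(\|\gamma\|_S+\|\gamma'\|_S\big)\;.
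\end{equation}
In particular, $2\|\beta^L\|_S^2\le\E\,\Psi^L(\alpha)^2\le K_\alpha$, uniformly in $S$.

We shall use the martingale central limit theorem in the following form. There is a universal increasing function $\omega$ with $\omega(0+)=0$ such that, if $\Theta\ge0$ is measurable at the starting time of $\mathcal M$, then
\begin{equation}\label{e:clt}
\big|\E\,e^{i\mathcal M}-\E\,e^{-\Theta/2}\big|\le\omega\big(\E[1\wedge|\langle\mathcal M\rangle-\Theta|]\big)\;.
\end{equation}
Indeed, by the Dambis--Dubins--Schwarz theorem, $\mathcal M=b(\langle\mathcal M\rangle)$ for a Brownian motion $b$ that is independent of $\Theta$. On the event $|\langle\mathcal M\rangle-\Theta|\le\eta$, the difference $\mathcal M-b(\Theta)$ is bounded by the oscillation of $b$ over $[(\Theta-\eta)_+,\Theta+\eta]$. The expectation of this oscillation is $O(\sqrt\eta)$.

\subsection{Space-time averages}

Fix a ladder and let $\ell_{N,j}$ be the largest power of two not exceeding $L_{N,j}$. Let $F=(F_N)$ be a sequence of functions that is bounded in $L^1(\mu_N)$. With $L=L_{N,j}$ and $\ell=\ell_{N,j}$, we set
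\[
\mathcal A_{N,j}(\chi,F)=\int L^{-d}\sum_x\chi(r,x/L)\,F_N\big(\tau_x\phi(L^2r)\big)\,dr\;.
\]
Given an integer $R\ge0$, we write $[F]_{N,j}$ for the average of $F_N(\tau_x\phi(t))$ over the box $[-(R+1)\ell^2,-R\ell^2)\times\{0,\dots,\ell-1\}^d$. By stationarity, its law does not depend on $R$.

\begin{lemma}\label{l:average}
\begin{enumerate}
\item If $\chi$ is a Schwartz function on $\R^{1+d}$, then
\[
\Lim\E\Big[1\wedge\Big|\mathcal A_{N,j}(\chi,F)-[F]_{N,j}\int\chi\Big|\Big]=0\;.
\]
\item For finitely many sequences $F^1,\dots,F^m$, the joint law of $([F^i]_{N,j})_{i\le m}$ converges under $\Lim$.
\end{enumerate}
\end{lemma}

\begin{proof}
By linearity, we may assume that $F_N\ge0$. For a power of two $\ell$, an \emph{$\ell$-box} is a translate of $[0,\ell^2)\times\{0,\dots,\ell-1\}^d$. Write $F_\square$ for the average of $F_N(\tau_x\phi(t))$ over a box $\square$, and set
\[
\varphi_N(\ell)=\E\sqrt{F_\square}\le\sqrt{\E F_N}\qquad\text{for an $\ell$-box }\square\;.
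\]

Let $\ell\le\ell'$ and tile an $\ell'$-box by $\ell$-boxes. Write $\Av$ for the mean over the tiles, and let $Z=\Av F_\square$ be the average over the large box. By concavity, $\Delta=\sqrt Z-\Av\sqrt{F_\square}$ is nonnegative, and $\E\Delta=\varphi_N(\ell')-\varphi_N(\ell)$. In particular, $\varphi_N$ is increasing. One has
\[
\Av\big(\sqrt{F_\square}-\sqrt Z\big)^2=2\sqrt Z\,\Delta\;,\qquad\Av\big(\sqrt{F_\square}+\sqrt Z\big)^2\le4Z\;.
\]
By Cauchy--Schwarz, $\Av|F_\square-Z|\le3Z^{3/4}\Delta^{1/2}$, and H\"older's inequality gives
\begin{equation}\label{e:hell}
\E\big(\Av|F_\square-Z|\big)^{1/2}\le2\,(\E F_N)^{3/8}\big(\varphi_N(\ell')-\varphi_N(\ell)\big)^{1/4}\;.
\end{equation}

The sequence $\lim_\CU\varphi_N(\ell_{N,j})$ is bounded and monotone in $j$, so it converges. Apply \eqref{e:hell} to the scales $\ell_{N,j}$ and $\ell_{N,j'}$. If $j$ and $j'$ are large, the averages of $F^1,\dots,F^m$ over a uniformly chosen tile are close in probability to their averages over the large box. By stationarity, the laws $\lim_\CU\mathrm{Law}([F^i]_{N,j})_{i\le m}$ therefore form a Cauchy sequence for the L\'evy--Prokhorov metric. This proves the second claim.

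For the first claim, fix a large integer $q$. For $j>q$ and $N$ large, both $2^{-q}\ell_{N,j}$ and $2^q\ell_{N,j}$ lie between $\ell_{N,j-q}$ and $\ell_{N,j+q}$. Hence
\[
\Lim\big(\varphi_N(2^q\ell_{N,j})-\varphi_N(2^{-q}\ell_{N,j})\big)=0\;.
\]
Take the $2^q\ell_{N,j}$-box centred at the origin and tile it by $2^{-q}\ell_{N,j}$-boxes. The number of tiles depends only on $q$, so \eqref{e:hell} shows that the averages over any two tiles differ by a quantity that tends to zero in probability under $\Lim$. The box defining $[F]_{N,j}$ is a union of tiles. The claim thus holds if $\chi$ is replaced by a function that is constant on each rescaled tile and vanishes outside the large box.

Since $L_{N,j}/\ell_{N,j}\in[1,2)$, this replacement can be made with an error in $L^1(\Omega)$ of at most $c_q\,\E F_N$, where $c_q\to0$ depends only on $\chi$ and $q$. It remains to let $q\to\infty$.
\end{proof}

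Choose a representing sequence $(u_N)$ for each $u\in\hh_\CU$. For $u,v\in\hh_\CU$, the functions $\bar u_N\cdot v_N$ are bounded in $L^1(\mu_N)$. By Lemma~\ref{l:average}(2) and Kolmogorov's extension theorem, there is a family of random variables $\mm(u,v)$ whose finite-dimensional distributions are the limits of those of $[\bar u\cdot v]_{N,j}$.

Null sequences give averages that vanish in $L^1$, so $\mm$ is a nonnegative sesquilinear form on each finite-dimensional subspace. By Fatou's lemma, $\E\,\mm(u,u)\le\|u\|^2$. Consequently,
\begin{equation}\label{e:m}
\E|\mm(u,u)-\mm(v,v)|\le\|u-v\|\,(\|u\|+\|v\|)\;.
\end{equation}

\subsection{Conclusion}\label{s:concl}

With $\Pi$ and $\Sigma$ as in Lemma~\ref{l:eff}, define
\[
\beta_r(k)=\sum_{t>r}e^{-(t-r)\Sigma(k)}\,\Pi\,\hat\alpha_t(k)\in\hh_\CU\;.
\]
Consider finite sums
\[
\gamma_r(k)=\sum_i\hat\chi_i(r,k)\,u_i\;,\qquad u_i\in\hh_\CU\;,\quad\hat\chi_i\in C_c^\infty((-S,t_+)\times\R^d)\;,
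\]
where the hat denotes the Fourier transform in space. We write $\gamma^N$ for the same sum with each $u_i$ replaced by $u_{i,N}$. We claim that
\begin{equation}\label{e:approx}
\Lim\|\beta^{L_{N,j}}-\gamma^N\|_S=\|\beta-\gamma\|_S\;.
\end{equation}
Since the semigroups are contractions, we may replace $\hat\alpha^L_t$ by $\hat\alpha_t$. The integrands on the left are then dominated by a fixed integrable function. By Lemma~\ref{l:res}, they are equicontinuous on compact sets that avoid the times in the support of $\alpha$. The limit along $\CU$ therefore commutes with the integral. The limit $j\to\infty$ is then given by Lemma~\ref{l:eff} and dominated convergence, which proves \eqref{e:approx}.

Taking $\gamma=0$ shows that $2\|\beta\|_S^2\le K_\alpha$ for all $S$. Using \eqref{e:m}, we can thus define
\begin{equation}\label{e:Theta}
\Theta(\alpha)=2\int_\R\int_{\R^d}\mm\big(\beta_r(k),\beta_r(k)\big)\,\dk\,dr
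\end{equation}
as a Bochner integral in $L^1$. This is a random nonnegative quadratic form in $\alpha$, and it has the invariances required in Definition~\ref{d:G}. Indeed, a spatial translation of $\alpha$ multiplies $\beta_r(k)$ by a phase, and a time translation shifts $r$. Since $\Sigma$ is homogeneous of degree two, a dilation replaces $\beta_r(k)$ by $\delta^{(d-2)/2}\beta_{r/\delta^2}(\delta k)$. None of these operations changes \eqref{e:Theta}.

Now let $\eta>0$. Choose $S$ so large that both \eqref{e:rho} and the expected contribution of $r<-S$ to \eqref{e:Theta} are smaller than $\eta$. Then choose $\gamma$ as above with $\|\beta-\gamma\|_S\le\eta$. For $N$ large,
\[
\CV_{L_{N,j}}(\gamma^N)=2\sum_{i,i'}\mathcal A_{N,j}\big(\bar\chi_i\chi_{i'},\ \bar u_i\cdot u_{i'}\big)\;.
\]
By Lemma~\ref{l:average}(1), this differs from
\[
\Theta_{N,j}=2\sum_{i,i'}[\bar u_i\cdot u_{i'}]_{N,j}\int\bar\chi_i\chi_{i'}\ \ge\ 0
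\]
by a quantity that tends to zero in probability under $\Lim$. We take $R\ge4S$ in the definition of the averages, so that $\Theta_{N,j}$ is measurable at time $-L_{N,j}^2S$. By \eqref{e:V} and \eqref{e:approx},
\[
\limsup_{j\to\infty}\lim_{N\to\CU}\E\big[1\wedge|\langle\mathcal M\rangle-\Theta_{N,j}|\big]\le K_\alpha\eta\;.
\]
By Parseval's identity, $\Theta_{N,j}$ converges in law under $\Lim$ to $2\iint\mm(\gamma_r(k),\gamma_r(k))\,\dk\,dr$. By \eqref{e:m}, this random variable is within $K_\alpha\eta$ of $\Theta(\alpha)$ in $L^1$. Combining these facts with \eqref{e:split}, \eqref{e:rho} and \eqref{e:clt}, and letting $\eta\to0$, we obtain
\[
\Lim\E\exp\big(i\Psi_N^{L_{N,j}}(\alpha)\big)=\E\,e^{-\Theta(\alpha)/2}\;.
\]
Since $\alpha$ was arbitrary and $\PP$ is compact, this proves Proposition~\ref{p:ladder}.\qed

\section{Proofs of the main theorems}\label{s:proofs}

\subsection{Proof of Theorem~\ref{t:count}}

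Consider sequences of scales $L_1<\dots<L_m$ with $L_{i+1}\ge2L_i$. We call such a sequence a \emph{chain} for a given system if one of the following holds.
\begin{itemize}
\item[(i)] $\dist(\Psi^{L_i},\GG)\ge\eta/2$ for all $i\le m$.
\item[(ii)] $\dist(\Psi^{L_i},\Psi^{L_{i+1}})\ge\eta/4$ for all $i<m$.
\end{itemize}
We claim that the length of chains is bounded, uniformly over all systems. If not, there is for every $N$ a system with a chain of length $2N$, and we may assume that these chains are all of the same type. Discard the first $N$ scales, and continue the sequence by doubling beyond its last element. This produces a ladder. The laws $\lim_\CU\Psi_N^{L_{N,j}}$ satisfy (i) for all $j$, or (ii) for all $j$. Both alternatives contradict Proposition~\ref{p:ladder}.

Now fix a system. By the bound on chains of type (i), only boundedly many dyadic intervals contain a scale $L$ with $\dist(\Psi^L,\GG)\ge\eta/2$. We remove these intervals.

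Next, set $L_1=1$. Given $L_i$, consider the set of $L\ge2L_i$ with $\dist(\Psi^L,\Psi^{L_i})>\eta/4$. If this set is empty, we stop. Otherwise, we choose $L_{i+1}$ in it, from the lowest dyadic interval that it meets. The $L_i$ form a chain of type (ii), so their number is bounded. We also remove the dyadic intervals that contain some $L_i$ or $2L_i$.

Let $J$ be a component of the remaining set, and let $L_i$ be the largest of the chosen scales below $J$. Then $J$ lies above $2L_i$ and, if $L_{i+1}$ exists, below the dyadic interval of $L_{i+1}$. The laws $\Psi^L$ with $L\in J$ are thus within $\eta/4$ of $\Psi^{L_i}$, and hence within $\eta/2$ of one another. Any one of them is within $\eta/2$ of an element of $\GG$, which we take as $\Psi_J$.\qed

\subsection{Proof of Theorem~\ref{t:rigid}}

If the statement fails, there are reaction-diffusion systems and scales $\ell_N\le L_N$ with $\ell_N\to\infty$, such that $\Psi_N^{L_N}\to\Psi^\lin$ while $\dist(\Psi_N^{\ell_N},\Psi^\lin)>\eta$. Denote by $\pp,\qq,Q(k),R(k)$ the operators on $\hh_\CU$ that correspond to the scales $L_N$, and by $\pp',\qq',Q'(k),R'(k)$ those that correspond to $\ell_N$.

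\medskip\noindent\emph{Step 1: the covariance determines $R(k)$ on constants.}
Let $S\to\infty$ in \eqref{e:split}, and use \eqref{e:rho}, \eqref{e:V} and the identity
\[
\int_0^te^{-2s\gamma}\,ds+(1-e^{-t\gamma})^2\int_0^\infty e^{-2s\gamma}\,ds=\int_0^te^{-s\gamma}\,ds\;,
\]
in which the second term is read as zero if $\gamma=0$. After a Laplace transform in $t$, this gives
\[
\int_0^\infty e^{-t}\,\E\,\Psi^L_t(f)^2\,dt=2\int\big\langle\hat f^L(k),R_L(k)\hat f^L(k)\big\rangle\,\dk\;.
\]
By Proposition~\ref{p:witten}(a), the convergence in law of $\Psi_N^{L_N}$ implies the convergence of the left hand side. By Lemma~\ref{l:res}, we can pass to the limit along $\CU$ on the right. Hence
\[
\int\langle\hat f(k),R(k)\hat f(k)\rangle\,\dk=\int\frac{|\hat f(k)|^2}{1+|k|^2}\,\dk
\]
for all real test functions $f$. Both sides come from real symmetric forms, since $S_t$ preserves real functions, so the identity extends to complex $f$. By continuity in $k$, we conclude that for every unit vector $e\in\C^n$ and every $k$,
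\begin{equation}\label{e:free}
\langle e,R(k)e\rangle=(1+|k|^2)^{-1}\;.
\end{equation}

\noindent\emph{Step 2: equality in the Cauchy--Schwarz inequality.}
At $k=0$, \eqref{e:free} reads $\langle e,\pp^2e\rangle=1$, so that $\qq e=0$ and $\pp e=e$. For a reaction-diffusion system, $\kappa_z=-1$ if $|z|=1$ and $\kappa_z=0$ if $|z|>1$. Since $T_ze=e$, this gives $C(k)e=|k|^2e$. By \eqref{e:Q},
\begin{equation}\label{e:Qe}
Q(k)e=(1+|k|^2)\,e+\qq Y(k)e\;,
\end{equation}
and the last term is orthogonal to $e$. Together with \eqref{e:free} and Lemma~\ref{l:res}, this shows that
\[
\langle e,Q(k)e\rangle\,\langle e,Q(k)^{-1}e\rangle=1\;.
\]
This is the case of equality in the Cauchy--Schwarz inequality for the vectors $Q(k)^{\pm1/2}e$. Thus $e$ is an eigenvector of $Q(k)$, which means that $\qq Y(k)e=0$.

\medskip\noindent\emph{Step 3: monotonicity.}
Since $\ell_N\le L_N$, one has $\qq'^2\le\qq^2$. It follows that $\qq'e=0$ and $\qq'Y(k)e=0$. The computation \eqref{e:Qe} at the scales $\ell_N$ then yields $R'(k)e=(1+|k|^2)^{-1}e$. By \eqref{e:Fs},
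\[
\lim_{N\to\CU}\big\|e^{-s\CH_{\ell_N}(k)}e-e^{-s|k|^2}e\big\|=0\qquad\text{for all }s>0,\ k\in\R^d\;.
\]
As in the proof of \eqref{e:approx}, $\beta^{\ell_N}$ converges along $\CU$ in the norm $\|\cdot\|_S$ to the $\C^n$-valued function $\sum_{t>r}e^{-(t-r)|k|^2}\hat\alpha_t(k)$. On $\C^n$-valued functions, $\CV_L=2\|\cdot\|_S^2$ is deterministic. We use \eqref{e:V} and \eqref{e:clt}, and then let $S\to\infty$ with the help of \eqref{e:rho}. This shows that $\lim_\CU\Psi_N^{\ell_N}=\Psi^\lin$, a contradiction.\qed

\subsection{Proof of Theorem~\ref{t:converse}}

Let $\Psi=\lim\Psi_N^{L_N}$, so that $\CS_\delta\Psi=\lim\Psi_N^{\delta L_N}$ for every $\delta>0$.

(1) Let $\delta_j$ be a sequence with $\delta_{j+1}\le\delta_j/2$. Then $L_{N,j}=1\vee\delta_jL_N$ defines a ladder, so $\CS_{\delta_j}\Psi$ converges to an element of $\GG$ by Proposition~\ref{p:ladder}. Any two sequences tending to zero have subsequences that can be interlaced into a single sequence of this type. Hence $\CS_\delta\Psi$ has only one limit point as $\delta\to0$. The argument for $\delta\to\infty$ is the same.

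(2) One has $\CS_{\delta^j}\Psi=\Psi$ for all $j$, so $\Psi\in\GG$ by (1). Realise $\Psi$ as a centred Gaussian field with covariance $\Theta$, conditionally on $\Theta$. Fix $\alpha$, and let $Z_R$ be the mean of $e^{i\Psi(\alpha')}$ over the spatial translates $\alpha'$ of $\alpha$ by the elements of $[0,R]^d$. By the invariance of $\Theta$,
\[
\E[Z_R\mid\Theta]=e^{-\Theta(\alpha)/2}\qquad\text{for every }R\;.
\]
If $\Psi$ is ergodic, then $Z_R$ converges in $L^2$ to a constant as $R\to\infty$. Thus $\Theta(\alpha)$ is deterministic and $\Psi$ is Gaussian.

(3) Let $\eta>0$ and let $\eta'$ be as in Theorem~\ref{t:rigid}. Choose $\delta\ge1$ with $\dist(\CS_\delta\Psi,\Psi^\lin)<\eta'$. For $N$ large, one has $\dist(\Psi_N^{\delta L_N},\Psi^\lin)\le\eta'$ and $L_N\ge1/\eta'$. Theorem~\ref{t:rigid} gives $\dist(\Psi_N^{L_N},\Psi^\lin)\le\eta$. Hence $\dist(\Psi,\Psi^\lin)\le\eta$ for every $\eta>0$.\qed

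\appendix
\section{Additional proofs}\label{s:app}

In this appendix, the constant $c$ may depend on the system. It does not enter any of the bounds in Proposition~\ref{p:witten}.

\subsection{The dynamics in infinite volume}

The construction is classical, see \cite{DR}. We recall it because the approximation is used below. For a finite box $\Lambda$, let $\phi^\Lambda$ start from $\phi(0)\sim\mu$, solve \eqref{e:SDE} for $x\in\Lambda$, and be constant in time outside $\Lambda$. Since $\Hess H\ge-c$, this process does not explode. Conditionally on the exterior configuration, it is the Langevin diffusion of the conditional Gibbs measure. It is therefore stationary and reversible for $\mu$.

For $\Lambda\subset\Lambda'$, let $\zeta=\phi^\Lambda-\phi^{\Lambda'}$. By \eqref{e:hess} and the lower bound on $D^2V$, one has $\frac d{dt}|\zeta_x|^2\le c\sum_{|y-x|\le2}|\zeta_y|^2$ for $x\in\Lambda$. Hence
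\[
\frac d{dt}\sum_{x\in\Lambda}e^{-|x|}|\zeta_x|^2\le c\sum_{x\in\Lambda}e^{-|x|}|\zeta_x|^2+c\sum_{x\notin\Lambda}e^{-|x|}|\zeta_x|^2\;.
\]
By stationarity, the expectation of the last sum tends to zero as $\Lambda\uparrow\Z^d$, uniformly in $\Lambda'$ and $t$. By Gronwall's lemma, each $\phi^\Lambda_x$ converges in $L^2$, locally uniformly in time.

The limit solves \eqref{e:SDE}, because $\partial_xH$ grows polynomially and $\mu$ has all moments. The same estimate gives pathwise uniqueness among solutions whose second moments are bounded in $x$ and locally bounded in $t$. The limit is thus a reversible Markov process, and its law is invariant under lattice translations. We extend it to $t\in\R$ by stationarity.

\subsection{Proof of Proposition~\ref{p:witten}}

(a) This is the argument of Lyons and Zheng \cite{LZ}. We may take $s=0<t$. Set $I=\int_0^t\sum_xf_x\cdot\partial_xH(\phi(r))\,dr$ and $D=X(\phi(t))-X(\phi(0))$. By \eqref{e:SDE}, $I+D$ is centred Gaussian with variance $2t\|f\|^2$. By reversibility, so is $I-D$. It remains to write $D=\frac12((I+D)-(I-D))$.

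\medskip
(b) Let $J_t$ solve $\partial_tJ_t=-\Hess H(\phi(t))J_t$ with $J_0=1$. More precisely, we define $J_t$ by its Dyson series in the terms $\kappa$ of \eqref{e:hess}. The propagator of $-D^2V(\phi_x(\cdot))$ over a time $t$ has norm at most $e^{ct}$. The series therefore converges, and $|J_t(y,x)|\le\Gamma_t(y-x)$ for a deterministic summable kernel $\Gamma_t$. We set
\[
(S_ta)_x(\phi)=\E\Big[\sum_yJ_t(y,x)^\top a_y(\phi(t))\ \Big|\ \phi(0)=\phi\Big]\;.
\]
Define $J^\Lambda_t$ and $S^\Lambda_t$ in the same way from $\phi^\Lambda$, with all indices restricted to $\Lambda$. The same bound holds for $J_t^\Lambda$, and its Dyson series converges term by term to that of $J_t$. Testing against bounded continuous local functions, we obtain $S_t^\Lambda\to S_t$ strongly.

Conditionally on the exterior of $\Lambda$, the Feynman--Kac formula identifies $S^\Lambda_t$ with the semigroup of the Witten Laplacian on one-forms over $\R^{n|\Lambda|}$, see \cite{HS}. Its quadratic form is the closure from $C_c^\infty$ of
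\[
\E\big[|Da|^2+a\cdot\Hess H\,a\big]\;.
\]
For real $a$, two integrations by parts give
\[
\E\big(a\cdot DH-\operatorname{div}a\big)^2=\E\Big[\sum_{i,i'}\partial_ia_{i'}\,\partial_{i'}a_i+a\cdot\Hess H\,a\Big]\le\E\big[|Da|^2+a\cdot\Hess H\,a\big]\;.
\]
The form is therefore nonnegative. Hence $S^\Lambda_t$, and in the limit $S_t$, is a semigroup of self-adjoint contractions. The strong continuity of $S_t$ follows from the Dyson series.

The derivative of $\phi^\Lambda(t)$ with respect to the noise at time $r\le t$ is $\sqrt2$ times the Jacobian from time $r$ to time $t$. The Clark--Ocone formula and the Markov property give the identity in (b) for $\phi^\Lambda$ and $S^\Lambda$. The Jacobians converge in probability and are dominated by $\Gamma$, so the integrands converge in $L^2$ and the identity passes to the limit.

\medskip
(c) For $u\in\hh$ and $p\in\R^d$, set
\[
\big(S_t(p)u\big)(\phi)=\sum_ye^{ip\cdot y}\,\E\big[J_t(y,0)^\top u(\tau_y\phi(t))\ \big|\ \phi(0)=\phi\big]\;.
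\]
By translation invariance, the map in (c) conjugates multiplication by $S_t(p)$ to $S_t$. Since $\Gamma_t$ is summable, $S_t(p)$ is continuous in $p$ for the operator norm. It is therefore a semigroup of self-adjoint contractions for every $p$, and not merely for almost every $p$.

Let $S^0_t$ be the strongly continuous semigroup on $\hh$ obtained by keeping only the term of order zero in the Dyson series. It does not depend on $p$, and we write $-A^0$ for its generator. By the Markov property, the series for $S_t(p)$ is the Dyson series of the bounded perturbation
\[
\CH(p)=A^0+\sum_ze^{ip\cdot z}\kappa_zT_z\;.
\]
Thus $S_t(p)=e^{-t\CH(p)}$, so that $\CH(p)$ is self-adjoint and nonnegative. Setting $A=\CH(0)$ gives \eqref{e:fibre}.\qed

\section{Symbolic index}

\begin{center}
\begin{tabular}{lll}
\toprule
Symbol & Meaning & Section\\
\midrule
$(U,V,\mu)$ & A system & 2.2\\
$\CT$ & Test functions for increments & 2.3\\
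$\Psi^L$, $\Psi^\lin$ & Increments at scale $L$ and of the linear equation & 2.3\\
$\CS_\delta$ & Parabolic rescaling & 2.3\\
$\PP$, $\GG$ & Laws of increments, invariant Gaussian mixtures & 2.3\\
$\CH(p)$, $A$ & Fibres of the Witten Laplacian, $A=\CH(0)$ & 3.1\\
$Y(k)$ & Factor of the first order term of $\CH$ & 3.2\\
$\pp_L$, $\qq_L$ & Slow and fast parts at scale $L$ & 3.2\\
$\Lim$, $\hh_\CU$ & Iterated limit along a ladder, ultraproduct & 3.3\\
$\Pi$, $\Sigma(k)$ & Limiting projection and effective operator & 3.3\\
$\CV_L$ & Martingale bracket & 4.1\\
$\mm$, $\Theta$ & Limiting local average and random covariance & 4.2, 4.3\\
\bottomrule
\end{tabular}
\end{center}

\end{document}
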